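# Gradient regularity for sign-changing solutions of Trudinger's equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weak solution of Trudinger's equation $\partial_t(|u|^{p-2}u)=\Delta_pu$, $1<p<\infty$, has a Hölder continuous spatial gradient, with no assumption on its sign. The same holds for bounded solutions of $\partial_t(|u|^{q-1}u)=\Delta_pu$ when $q$ is near $p-1$. We also prove gradient regularity up to the boundary for zero Dirichlet data; for nonnegative solutions this covers the whole super-critical fast diffusion range. In contrast, signed solutions in that range can have unbounded gradient. The main new tool is a pointwise estimate of Alt–Caffarelli–Friedman type, valid for all $p$.

## 1. Introduction

Let $n\ge2$, $p>1$ and $q>0$. We study
$$\partial_t(|u|^{q-1}u)=\Delta_pu.\tag{1}$$
For $q=p-1$ this is Trudinger's equation [Tr]. The super-critical fast diffusion range is
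$$p-1<q<\frac{n(p-1)}{(n-p)_+}.\tag{2}$$

### Previous results

For *nonnegative* solutions in the range (2), Bögelein, Duzaar, Gianazza, Liao and Scheven [BDGLS1] proved interior Hölder continuity of $Du$. Strunk [St] extended this to general vector fields. For Trudinger's equation, Lindqvist, Parviainen and Siltakoski [LPS] proved that strictly positive solutions are Lipschitz in space. Very recently, [BDGLS2] obtained gradient Hölder estimates for all nonnegative solutions.

*Signed* solutions of Trudinger's equation are Hölder continuous [BDL], and for some $p$ their gradient has slightly improved integrability [BDKS]. For Hölder continuity with other $q$, see [LS, Sk, CHSL]. To my knowledge, even boundedness of $Du$ was open for signed solutions of Trudinger's equation with $p\neq2$. The difficulty is that $u$ crosses zero with nonzero slope, exactly where the coefficient of $u_t$ vanishes or blows up. Neither Harnack's inequality nor addition of constants is available there.

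At the *boundary*, higher regularity is known for $p=2$ [DKV, JX], and Carleson and boundary Harnack estimates are known in the range (2) [GJ]. Global gradient regularity is posed as an open problem in [St, Remark 1.4].

### New results

We allow coefficients:
$$\partial_t(|u|^{q-1}u)=\operatorname{div}A_G(Du),\qquad A_G(\xi)=(G\xi\cdot\xi)^{\frac{p-2}2}G\xi.\tag{3}$$
Here $G(x,t)$ is symmetric, uniformly positive definite and $\gamma$-Hölder continuous in $(x,t)$, with seminorm $[G]$. Put $Q_r=B_r\times(-r^p,0]$.

**Theorem A (interior regularity).** *There are $\alpha,\beta\in(0,1)$, depending only on $n,p,\gamma$, with the following property. If $|q-(p-1)|\le\beta$ and $u$ is a bounded weak solution of (3) in $Q_1$, of arbitrary sign, then $\|Du\|_{C^\alpha(Q_{1/2})}\le C$. The constant depends only on $n,p,\gamma$, $\|u\|_\infty$, and the ellipticity and Hölder norm of $G$.*

*In particular, every weak solution of Trudinger's equation in $Q_{2R}$ satisfies, for $(x,t),(y,s)\in Q_R$,*
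$$|Du(x,t)|\le\frac CR\sup_{Q_{2R}}|u|,\qquad |Du(x,t)-Du(y,s)|\le\frac CR\Big(\frac{|x-y|+|t-s|^{1/p}}R\Big)^\alpha\sup_{Q_{2R}}|u|,$$
*with $C$ and $\alpha$ depending only on $n,p$.*

**Theorem B (boundary regularity).** *Let $\Omega$ be a smooth bounded domain and let $u\in L^p(0,T;W^{1,p}_0(\Omega))$ be a bounded weak solution of (1). Assume either*

1. *$|q-(p-1)|\le\beta(n,p)$, or*
2. *$q$ satisfies (2) and $u\ge0$.*

*Then $Du$ is Hölder continuous on $\overline\Omega\times[\tau,T]$ for every $\tau>0$.*

These theorems rest on the next one. A solution is *ancient* if it is defined on $\mathbb R^n\times(-\infty,0]$. "Affine" always means an affine function of $x$ alone.

**Theorem C (two-phase estimate and Liouville theorem).**

1. *Let $u,v\ge0$ be bounded and continuous in $Q_{4R}$, with $uv\equiv0$. Suppose each solves Trudinger's equation where it is positive. Then for $(x,t),(y,t)\in Q_R$,*
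$$u(x,t)\,v(y,t)\le C(n,p)\,\frac{|x-y|^2}{R^2}\,\sup_{Q_{4R}}u\,\sup_{Q_{4R}}v.$$
2. *An ancient solution of Trudinger's equation with $\sup_{Q_R}|u|=O(R)$ as $R\to\infty$ is affine.*

Part 1 substitutes for the monotonicity formula of [ACF]. It implies that positive homogeneous $p$-harmonic functions in two disjoint cones, vanishing on the boundaries, have degrees whose sum is at least $2$. For $p=2$ this is the Friedland–Hayman inequality [FH]; a planar result for general $p$ is in [DK].

Some restriction on $q$ is necessary in Theorem A, and the sign assumption in [BDGLS1, St] cannot be dropped.

**Theorem D (counterexample).** *Let $n=p=2$ and $q\ge33$, so that (2) holds. There is a continuous ancient solution of (1) with $u(x,0)=c|x|^a$, where $c>0$ and $0<a<32/(q-1)\le1$. Its gradient is unbounded near the origin.*

The constants $\alpha,\beta$ come from compactness and are not explicit. We treat the fields $A_G$, not the full class of [St].

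**Method.** We double variables in $\log u_+(x,t)+\log u_-(y,t)$. Doubling with reflected directions comes from [IL] (see also [AC]), and the use of logarithms is in the spirit of [Ko]. The equality case, combined with an improvement of flatness, gives the Liouville theorem. A "decay or regularity" alternative, like that of [DS], then gives Theorems A and B. The counterexample is a signed relative of the focusing solutions of [AG].

## 2. Preliminaries

Until Section 7, $q$ lies in a fixed compact set $\mathcal I$. We take $\mathcal I=[\frac{p-1}2,2(p-1)]$, except for Theorem B(2), where $\mathcal I=\{q\}$. Constants may depend on $n,p,\gamma,\mathcal I$. Set
$$b(s)=|s|^{q-1}s,\qquad \nu=\min\{1,\min\mathcal I\},\qquad P_r=B_r\times(-r^{q+1},0].$$
Cylinders contain their top, and neighbourhoods are relative to the cylinder. For a matrix $H$ write $H[X]=HX\cdot X$.

A *solution* is a locally bounded $u\in L^p_{\rm loc}(W^{1,p}_{\rm loc})$ satisfying the equation in distributions. For $M\neq0$, the map
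$$u\mapsto M^{-1}u(Rx,|M|^{q+1-p}R^pt)$$
preserves (3), with $G$ rescaled accordingly. We write $u_R$ for the case $M=R$.

We use the standard chain rule in time [AL, BDL]. It gives continuity in time with values in $L^{q+1}_{\rm loc}$, and it justifies $\partial_tb(u)\,(u-l)_+=\partial_t\mathfrak g(u,l)$ for affine $l$. Here, by [BDL, Lemma 2.2],
$$\mathfrak g(u,l)=\int_l^ub'(s)(s-l)_+\,ds\asymp(|u|+|l|)^{q-1}(u-l)_+^2.\tag{4}$$

We also use the following known results.

**(K1)** For Trudinger's equation local boundedness is automatic, and $\operatorname{osc}_{Q_r}u\le C(r/R)^{\eta}\sup_{Q_R}|u|$ for some $\eta>0$ [BDL]. A nonnegative solution in a cylinder that is positive at one point is positive everywhere at later times ([BDL, Proposition B.1]; see [BDGLS2, §2]).

**(K2)** In the range (2), signed solutions of (1) are continuous [LS, Sk]. Nonnegative ancient solutions have the following properties, where $\mathcal C_R$ is the cube of size $R$ centred at $0$ [BDGLS1, Proposition 1.8 and Theorem 1.13].

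- If $u(\cdot,t_0)\ge M$ on a fraction $\vartheta$ of $\mathcal C_R$, then $u>0$ on $\mathcal C_R$ at time $t_0+c(\vartheta)M^{q+1-p}R^p$, provided this time is at most $0$.
- If $u(\cdot,0)=0$ on $\mathcal C_R$, then $u\le C(s/R^p)^{1/(q+1-p)}$ on $\mathcal C_{R/2}\times(-s/2,0]$.

**(K3)** If $u$ solves (3) in $Q_1$ with $\frac12\le u\le2$, $\frac12I\le G\le2I$ and $[G]\le1$, then $u$ and $Du$ are uniformly bounded in $C^{\alpha_0}(Q_{1/2})$ for some $\alpha_0\in(0,1)$.

Indeed, $v=u^q$ solves $v_t=\operatorname{div}\big((u^{1-q}/q)^{p-1}A_G(Dv)\big)$. It is Hölder continuous by [DB, Chapters III–IV], so the Schauder estimate [St, Theorem 4.1] applies. By classical theory [LSU], a positive solution of (1) is then smooth near every point where $Du\ne0$.

**(K4)** Let $Z_i,Y$ be smooth vector fields on an open set and let $W$ be smooth with $(\sum Z_i^2+Y)W\ge0$. Then the set where $W$ attains its maximum is invariant under the flows of the $Z_i$ [Bo].

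**Lemma 1 (compactness).** *Let $u_j$ be locally uniformly bounded solutions of (3), with $q_j\to q$ and $G_j\to I$ locally uniformly. A subsequence converges a.e. to a solution $U$ of (1). If $U$ is continuous, the convergence holds in $L^\infty_{\rm loc}$.*

*Proof.* The energy estimate bounds $Du_j$ in $L^p_{\rm loc}$. So the functions $b_j(u_j)$ have uniformly small spatial translation differences in $L^1_{\rm loc}$, and their time derivatives are locally bounded in $L^{p'}(W^{-1,p'})$. By the Aubin–Lions–Simon lemma, a subsequence satisfies $u_j\to U$ a.e. We may also assume $A_{G_j}(Du_j)\rightharpoonup\bar A$, so that $\partial_tb(U)=\operatorname{div}\bar A$. For a test function $\phi\ge0$, the chain rule for $u_j$ and for $U$ gives
$$\iint\phi\,A_{G_j}(Du_j)\cdot Du_j=\iint\Big(\tfrac{q_j}{q_j+1}|u_j|^{q_j+1}\phi_t-u_jA_{G_j}(Du_j)\cdot D\phi\Big)\to\iint\phi\,\bar A\cdot DU.$$
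Minty's argument yields $\bar A=A_I(DU)$.

Suppose $U$ is continuous. Fix a point $z_0$ and numbers $U(z_0)<k<k'$ with $0\notin[k,k']$. On a small cylinder around $z_0$ we have $|\{u_j>k\}|\to0$. For constant levels in $[k,k']$, the weight in (4) is bounded above and below. The energy inequalities at these levels are therefore those of the parabolic $p$-Laplacian, uniformly in $j$. De Giorgi's iteration [DB] gives $u_j\le k'$ in a fixed neighbourhood of $z_0$ for large $j$. Apply the same argument to $-u_j$ and use a finite covering. ∎

## 3. The two-point maximum principle

If $u>0$ solves (1), then wherever $Du\ne0$ the function $f=\log u$ satisfies
$$\tfrac q{p-1}u^{q+1-p}f_t=\operatorname{tr}\big(\sigma(Df)^2D^2f\big)+|Df|^p.\tag{5}$$
Here, for $\lambda>0$ and $|e|=1$,
$$\sigma(\lambda e)=\lambda^{\frac{p-2}2}\Big(e\otimes e+\frac{I-e\otimes e}{\sqrt{p-1}}\Big).$$
For Trudinger's equation the coefficient of $f_t$ is $1$.

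For $0<\varepsilon\le\frac12$ and $0<\kappa\le1$ define
$$\omega(r)=\varepsilon+\int_0^rs^{-\varepsilon}e^{-2\kappa\sqrt s}\,ds.$$
For $0<r\le1$ we have $\lim_{\varepsilon\to0}\omega(r)\le r$ and
$$\omega\ge\varepsilon+re^{-2\kappa\sqrt r},\qquad\frac\omega{\omega'}\le15(r+\varepsilon),\qquad\Gamma:=-\frac{\omega''}{\omega'}=\frac\varepsilon r+\frac\kappa{\sqrt r}.\tag{6}$$
For a smooth function $\psi(x,t)$ put $\mu=|D\psi|+|D^2\psi|+|\psi_t|$. In the next lemma, maxima may be relative to present and earlier times only.

**Lemma 2.** *There is $c_0>0$, independent of $\varepsilon,\kappa,\psi$, such that neither of the following functions has a local maximum at a point where*
$$r>0,\qquad r+\varepsilon\le c_0,\qquad\mu\sqrt{r+\varepsilon}\le c_0\kappa.\tag{7}$$

*(a) $\log u(x,t)+\log v(y,t)-2\log\omega(r)-\psi(x,t)$, where $r=|x-y|$ and $u,v$ are positive solutions of Trudinger's equation near $(x,t)$ and $(y,t)$ respectively.*

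*(b) $\log u(x,t)-\log\omega(r)-\psi(x,t)$, where $r=x_n$ and $0<u\le M$ solves (1) with $q\ge p-1$. Here $c_0$ may depend on $M$.*

*Proof.* (a) Put $f=\log u$, $g=\log v$ and $h=2\log\omega$. At a local maximum let $e=(x-y)/r$ and $\lambda=h'(r)$. Then
$$Df=\lambda e+D\psi,\qquad Dg=-\lambda e,\qquad h''=-\lambda\Gamma-\tfrac12\lambda^2.$$
By (6) and (7), for small $c_0$,
$$\lambda\ge1,\qquad\frac\mu\lambda\le Cc_0,\qquad\mu+\frac{\mu^2}{\lambda^2r}\le Cc_0\Gamma.\tag{8}$$
Both gradients are nonzero, so $f$ and $g$ are smooth nearby by (K3). Hence $f_t+g_t\ge-\mu$, and for all $X,Y\in\mathbb R^n$,
$$D^2f[X]+D^2g[Y]\le H[X-Y]+D^2\psi[X],\qquad H=h''e\otimes e+\frac\lambda r(I-e\otimes e).$$

Take an orthonormal basis $e_1=e,e_2,\dots,e_n$ and set
$$X_i=\sigma(Df)e_i,\qquad Y_1=-\sigma(Dg)e_1,\qquad Y_i=\sigma(Dg)e_i\quad(i\ge2).$$
Since $\sigma$ is even, $X_i-Y_i=\lambda^{\frac{p-2}2}\big(2\delta_{i1}e+O(\mu/\lambda)\big)$. As $h''<0$,
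$$\sum_iH[X_i-Y_i]\le\lambda^{p-2}\Big[\Big(4-\frac{C\mu}\lambda\Big)h''+\frac{C\mu^2}{\lambda r}\Big]\le-2\lambda^p+\lambda^{p-1}\Big(-3\Gamma+C\mu+\frac{C\mu^2}{\lambda^2r}\Big).$$
Also $|Df|^p+|Dg|^p\le2\lambda^p+C\mu\lambda^{p-1}$ and $\sum_i D^2\psi[X_i]\le C\mu\lambda^{p-1}$. When we add the equations (5) for $f$ and $g$, the terms $2\lambda^p$ cancel:
$$-\mu\le f_t+g_t\le\lambda^{p-1}\Big(-3\Gamma+C\mu+\frac{C\mu^2}{\lambda^2r}\Big).$$
This contradicts (8) for small $c_0$.

(b) Now put $\lambda=\omega'/\omega$, so that (8) still holds. At a local maximum,
$$Df=\lambda e_n+D\psi,\qquad f_t\ge-\mu,\qquad D^2f\le-(\lambda\Gamma+\lambda^2)e_n\otimes e_n+D^2\psi.$$
Since $u^{q+1-p}$ is bounded, (5) gives $-C\mu\le\lambda^{p-1}(-\Gamma/2+C\mu)$. This again contradicts (8). ∎

**Proof of Theorem C(1).** By scaling and homogeneity assume $R=\frac12$ and $u,v\le1$. Take $\kappa=1$ and $\zeta=(1-|x|^2)(1+t)$. Let $L^2$ be the maximum of
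$$\frac{\zeta(x,t)^8\,u(x,t)\,v(y,t)}{\omega(|x-y|)^2}$$
over $|x|,|y|,|x-y|\le1$ and $-1\le t\le0$.

Suppose $L>0$. At a maximum point $\zeta,u,v$ are positive, and $r=|x-y|>0$ because $uv\equiv0$. By (6), $r+\varepsilon\le C\zeta^4/L$. For $\psi=-8\log\zeta$ we have $\mu\le C\zeta^{-2}$, so $\mu\sqrt{r+\varepsilon}\le CL^{-1/2}$. If $L$ is large, then $r<1-|x|$ and (7) holds, contrary to Lemma 2(a). Thus $L\le C(n,p)$. Let $\varepsilon\to0$. ∎

For a signed solution and $x\ne y$ define
$$J_u(x,y,t)=\frac{4u_+(x,t)\,u_-(y,t)}{|x-y|^2}.$$

**Lemma 3 (equality case).** *Let $u$ be an ancient solution of Trudinger's equation with $J_u\le1$. If $J_u(x_0,y_0,t_0)=1$, then for all $t\le t_0$, $u$ equals one affine function $l$ with $|Dl|=1$.*

*Proof.* Call points with $J_u=1$ contact points, and their times contact times. Near a contact point write
$$W=\log J_u=f(x,t)+g(y,t)-2\log(r/2),\qquad f=\log u_+,\quad g=\log u_-.$$
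With $r=|x-y|$, $e=(x-y)/r$ and $\lambda=2/r$,
$$Df=\lambda e+D_xW,\qquad Dg=-\lambda e+D_yW.\tag{9}$$
At the contact point $DW=0$, so $W$ is smooth nearby.

Let $\mathcal R=I-2e\otimes e$, and let $e_i$ now denote the standard basis. Define vector fields in the variables $z=(x,y)$ by
$$Z_i=\big(\sigma(\lambda e)e_i,\ \mathcal R\,\sigma(\lambda e)e_i\big).$$
The two components differ by $2\lambda^{(p-2)/2}(e\cdot e_i)e$. Therefore
$$\sum_iD^2W[Z_i]=\operatorname{tr}\big(\sigma(\lambda e)^2(D^2f+D^2g)\big)+2\lambda^p.$$
Compare this with (5), using (9) and the fundamental theorem of calculus. We obtain
$$\mathcal LW:=\sum_iD^2W[Z_i]+B\cdot DW-W_t=0$$
near the contact point, for a smooth vector field $B$.

*Step 1: all times slightly before a contact time are contact times.* Let $\mathcal B$ be a small closed ball of radius $\varrho$ about $z_0=(x_0,y_0)$. For a large constant $C$, the function $\phi=\varrho^2-|z-z_0|^2-C(t-t')$ satisfies $\mathcal L\phi>0$. Suppose $t'<t_0$ is close to $t_0$ and $W(\cdot,t')<0$ on $\mathcal B$. For small $\eta>0$, the weak maximum principle gives $W+\eta\phi\le0$ on $\mathcal B\times[t',t_0]$. At $(z_0,t_0)$ this is false if $t_0-t'<\varrho^2/C$.

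*Step 2: the profile at a contact time $t<0$.* Take a contact pair at time $t$. Let $d$ be the signed distance to its perpendicular bisector, positive at the first point, and let $x^*$ be the reflection of $x$ in that hyperplane. The fields $Z_i$ are tangent to the connected manifold
$$\mathcal M=\{(x,x^*):d(x)>0\}$$
and span its tangent spaces. By (K4), the contact set is open in $\mathcal M$. It is also closed, so it is all of $\mathcal M$. Then (9) gives $Df=Dd/d$ in $\{d>0\}$. Together with $J_u(x,x^*,t)=1$, this yields
$$u(\cdot,t)=a\,d_+-a^{-1}d_-\qquad\text{for some }a>0.$$

*Step 3: conclusion.* By Steps 1 and 2, every slice in some time interval $(t',t_0)$ has this form. In that interval the equation gives $u_t=0$ wherever $u\ne0$. By continuity, $u$ is independent of time on $[t',t_0]$. It is therefore $p$-harmonic, which forces $a=1$, so $u=l:=d$.

If the maximal interval ending at $t_0$ on which $u=l$ had a finite left endpoint, that endpoint would be a contact time. The same argument would then extend the interval. ∎

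## 4. Solutions close to a nonzero linear function

This section applies to every $q\in\mathcal I$.

**Lemma 4 (linearized equation).** *Let $\frac12\le|\xi|\le2$, and let $|w|\le1$ be a distributional solution of*
$$q|\xi\cdot x|^{q-1}w_t=\operatorname{div}(A_I'(\xi)Dw)\quad\text{in }P_1.\tag{10}$$
*Then there is an affine $l^*$ with $|l^*(0)|+|Dl^*|\le C_1$ and $|w-l^*|\le C_1(|x|^{1+\nu}+|t|)$ in $P_1$.*

*Proof.* It suffices to prove the estimate near the origin. After a rotation and dilations, we may assume
$$mw_t=\Delta w\ \text{ in }\Sigma_1,\qquad m=|x_n|^{q-1},\quad\Sigma_R=(-R,R)^n\times(-R,0).$$
Write $x=(x',x_n)$ and mollify in $(x',t)$, using only past times. Any derivative $v$ of the mollified function in $(x',t)$ solves the same equation and is bounded. The equation bounds $v_{x_nx_n}$ by a multiple of the integrable function $1+m$, so $Dv$ is bounded too. This justifies the calculations below, whose constants do not depend on the mollification.

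Let $\frac12\le r<R\le\frac34$ and $0<\eta<1$. Testing with $v\zeta^2$ and $v_t\zeta^2$, for a cutoff $\zeta$, gives
$$\iint_{\Sigma_r}(v^2+|Dv|^2)\le\frac C{(R-r)^2}\iint_{\Sigma_R}(1+m)v^2,\tag{11}$$
$$\iint_{\Sigma_r}mv_t^2\le\eta\iint_{\Sigma_R}v_t^2+\frac C{\eta(R-r)^2}\iint_{\Sigma_R}|Dv|^2.\tag{12}$$
For $0<h\le\frac14$ we have the one-dimensional inequality
$$\int_{-R}^R(1+m)v^2\,dx_n\le Ch^\nu\int_{-R}^Rv_{x_n}^2\,dx_n+Ch^{-q-1}\int_{-R}^R\min\{1,m\}\,v^2\,dx_n.$$
To see it, compare the weights on $|x_n|\ge h$. On $|x_n|<h$, use $\int_{-h}^h(1+m)\le Ch^\nu$ and $\sup v^2\le C\int v_{x_n}^2+C\int_{1/4}^{1/2}v^2$.

Insert this in (11), with $h^\nu$ a small multiple of $(R-r)^2$. The usual absorption lemma [Gi, Lemma 6.1] gives, for some $N_0$,
$$\iint_{\Sigma_r}(v^2+|Dv|^2)\le\frac C{(R-r)^{N_0}}\iint_{\Sigma_R}\min\{1,m\}\,v^2.\tag{13}$$
Now apply (13) to $v_t$ and then (12), using the intermediate radius $(r+R)/2$ and taking $\eta$ a small multiple of $(R-r)^{N_0}$. Absorbing again bounds $v_t$ in $L^2$ by $Dv$ on a larger box. With (13), this gives
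$$\iint_{\Sigma_r}(v_t^2+|Dv|^2)\le C(r,R)\iint_{\Sigma_R}v^2.$$

By induction, each such $v$ and its derivative $v_{x_n}$ are bounded in $L^2(\Sigma_{1/2})$. Sobolev embedding in $(x',t)$ and then in $x_n$ bounds each $v$ in $L^\infty(\Sigma_{1/2})$. The equation gives $|v_{x_nx_n}|\le C(1+m)$, hence $|v_{x_n}|\le C$. So $w_t$ is bounded and $Dw$ is $\nu$-Hölder continuous in $x$. Take $l^*$ to be the spatial Taylor polynomial at the origin, and remove the mollification. ∎

Fix $\rho\in(0,\frac14)$ with $\rho^\gamma\le\frac12$ and $2C_1(2\rho)^{1+\nu}\le\rho/8$.

**Lemma 5 (improvement of flatness).** *There is $\delta\in(0,1)$ with the following property. Let $u$ solve (3) in $P_1$ with $G(0,0)=I$, and let $l$ be affine. Suppose*
$$\tfrac12\le|Dl|\le2,\qquad|l(0)|\le\delta,\qquad|u-l|\le\varepsilon\le\delta,\qquad[G]\le\delta\varepsilon.$$
*Then $|u-l-\varepsilon l^*|\le\rho\varepsilon/2$ in $P_\rho$ for some affine $l^*$ with $|l^*(0)|+|Dl^*|\le C_1$.*

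*Proof.* Consider a sequence of counterexamples with $\delta\to0$; we omit the index. Along a subsequence the exponents converge, $Dl\to\xi$, and $w=(u-l)/\varepsilon$ converges weakly-$*$ in $L^\infty$ to some $w_\infty$.

*Step 1: energy estimate.* Put $s=\min\{p,2\}$, $N=\max\{p,2\}$, and
$$F=\frac{A_G(Du)-A_I(Dl)}\varepsilon,\qquad E=(1+\varepsilon|Dw|)^{p-2}|Dw|^2.$$
Then $\partial_tb(u)=\varepsilon\operatorname{div}F$. Where $|Dw|\ge1$ we have $c|Dw|^s\le E\le C|Dw|^N$. Since $|G-I|\le2\delta\varepsilon$, the standard monotonicity inequalities and Taylor's formula give
$$F\cdot Dw\ge cE-C,\qquad|F|\le C(1+E^{1-1/N}),\qquad|F-A_I'(Dl)Dw|\le C\delta(1+E).\tag{14}$$

Let $|k|\le2$ and $l_k=l+\varepsilon k$. Let $0\le\zeta\le1$ be a cutoff vanishing near the parabolic boundary of $P_1$. Test the equation with $\varepsilon^{-1}(w-k)_+\zeta^N$. By (4), (14) and Young's inequality,
$$\begin{aligned}&\sup_t\int\min\{1,|l_k|^{q-1}\}(w-k)_+^2\zeta^N\,dx+\iint_{\{w>k\}}E\zeta^N\\&\qquad\le C\big(1+\|D\zeta\|_\infty^N+\|\zeta_t\|_\infty\big)\iint_{\{w>k,\ \zeta>0\}}\big(1+|l_k|^{q-1}\big).\end{aligned}\tag{15}$$
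Taking $k=-2$ bounds $E$ in $L^1_{\rm loc}$.

*Step 2: the limit equation.* We have
$$\partial_t(\bar mw)=\operatorname{div}F,\qquad\bar m=\int_0^1b'(l+\vartheta\varepsilon w)\,d\vartheta\le C(1+|l|^{q-1}).$$
The weights $\bar m$ are equi-integrable and converge a.e., hence in $L^1$, to $q|\xi\cdot x|^{q-1}$. By the last inequality in (14), $w_\infty$ solves (10). Lemma 4 gives $l^*$ with $|w_\infty-l^*|\le\rho/8$ in $P_{2\rho}$.

Away from the hyperplane $\{\xi\cdot x=0\}$, (K3) shows that $Du\to\xi$ locally uniformly. There $\bar m$ converges locally uniformly to a positive limit and has locally bounded spatial gradient. So $\bar mw$ solves a linear uniformly parabolic equation in divergence form, whose source is the divergence of a bounded field. By the De Giorgi–Nash estimate [LSU], $w\to w_\infty$ locally uniformly off the hyperplane.

*Step 3: uniform control across the hyperplane.* Replace $l$ by $l+\varepsilon l^*$ and $w$ by $w-l^*$. The new $w$ is still bounded, so (15) remains valid. By Step 2,
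$$\operatorname*{ess\,sup}_{-(2\rho)^{q+1}<t<0}\big|\{x\in B_{2\rho}:w(x,t)>\rho/4\}\big|\to0.\tag{16}$$
Rotate so that $Dl$ is parallel to $e_n$. Let $k_i=\rho/2-2^{-i}\rho/4$. Take standard nested cutoffs $\zeta_i$, supported in $P_{2\rho}$ and equal to $1$ on $P_\rho\cup\operatorname{supp}\zeta_{i+1}$. Define
$$S_i=\{w>k_i,\ \zeta_i>0\},\qquad v_i=(w-k_i)_+\zeta_i^N,\qquad a_i=\operatorname*{ess\,sup}_t|S_i(t)|,$$
where $S_i(t)$ is the time slice. Let $Y_i$ be the measure of the set of $(x',t)$ for which the line in direction $e_n$ meets $S_i$ in positive length.

The integral of $1+|l_k|^{q-1}$ along each such line in $B_1$ is bounded. So the right side of (15), for $k_i$ and $\zeta_i$, is at most $C^{i+1}Y_i$. In particular $\iint|Dv_i|^s\le C^{i+1}Y_i$.

On $S_{i+1}$ we have $v_i\ge2^{-i-3}\rho$. On each time slice, $\|v_i\|_s\le C|S_i(t)|^{1/n}\|Dv_i\|_s$. Hence
$$Y_{i+1}\le C^{i+1}\iint\sup_{x_n}v_i^s\,dx'dt\le C^{i+1}\iint v_i^{s-1}|Dv_i|\,dx\,dt\le C^{i+1}a_i^{\frac{s-1}n}Y_i.\tag{17}$$
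Every measurable $S\subset B_1$ satisfies $\int_S\min\{1,|l_k|^{q-1}\}\ge c|S|^{q+1}$, because $|l_k|\ge c|S|$ on half of $S$. The first term in (15) therefore gives
$$a_{i+1}^{q+1}\le C^{i+1}Y_i.$$

Since $Y_i$ is nonincreasing, these inequalities imply $Y_{i+2}\le C^{i+1}Y_i^{1+\chi}$ for a fixed $\chi>0$. By (16) and (17), $Y_1$ tends to zero along the sequence of counterexamples. Far enough along that sequence, the recursion forces $Y_i\to0$ as $i\to\infty$. This means $w\le\rho/2$ in $P_\rho$. The same argument applies to $-u$, and we have a contradiction. ∎

Fix $\Theta=\max\{2/\alpha_0,\ 2\max\mathcal I+2\}$. Call $u$ **$(\alpha,K)$-regular** if for every $0<r\le1/K$ there is an affine $l$ with
$$|Dl|\le K,\qquad|u-l|\le Kr^{1+\alpha}\quad\text{a.e. in }B_r\times(-r^\Theta,0].$$
Solutions as in (K3) are $(\alpha_0,K)$-regular with a uniform $K$. A fixed rescaling changes only $K$.

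**Proposition 6.** *There are $\varepsilon_0>0$, $\alpha_1\in(0,\alpha_0)$ and $K$ such that the following hold for every unit vector $e$.*

*(a) If $u$ solves (3) in $P_1$, with $G(0,0)=I$, $[G]\le\delta\varepsilon_0$ and $|u-e\cdot x|\le\varepsilon_0$, then $u$ is $(\alpha_1,K)$-regular.*

*(b) If $u$ is a continuous ancient solution of (1) and $u_{R_j}\to e\cdot x$ uniformly in $P_1$ for some $R_j\to\infty$, then $u$ is affine.*

*Proof.* Suppose $|u-e\cdot x|\le\varepsilon\le\varepsilon_0\le\delta/4$ and $[G]\le\delta\varepsilon$. Iterating Lemma 5 gives affine functions $l_k$ with
$$|u_{\rho^k}-l_k|\le2^{-k}\varepsilon\ \text{ in }P_1,\qquad|Dl_{k+1}-Dl_k|\le C_12^{-k}\varepsilon.\tag{18}$$
The condition on $G$ persists because $\rho^\gamma\le\frac12$. The slopes stay in $[\frac12,2]$ if $\varepsilon_0$ is small. So the iteration stops only when $|l_k(0)|>\delta$.

(a) Take $\varepsilon=\varepsilon_0$. Define $\vartheta$ by $(1+\alpha_0)(1-\vartheta)=1+\alpha_0/2$, and choose $\alpha_1\le\alpha_0/2$ with $\rho^{\alpha_1}\ge2^{-\vartheta}$. Then (18) gives the required approximation at all radii down to the stopping scale, if there is one.

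Suppose the iteration stops at $k$. Then $\delta<|l_k(0)|\le C$, and $u_{\rho^k}/l_k(0)\in[\frac12,2]$ on $B_{\delta/8}\times(-1,0]$. By (K3) and (18), for each $s\le1$ an affine function of bounded slope approximates $u_{\rho^k}$ on $B_s\times(-s^\Theta,0]$ with error at most
$$C\min\{2^{-k},s^{1+\alpha_0}\}\le C2^{-k\vartheta}s^{1+\alpha_0/2}.$$
For $u$, at radius $r=s\rho^k$, this is an error of at most $Cr^{1+\alpha_1}$.

(b) Start the iteration from $u_{R_j}$, with $\varepsilon=\varepsilon_j\to0$. By (18) it does not stop while $R_j\rho^k\ge2|u(0,0)|/\delta$. So on each fixed large $P_R$, $u$ is within $\varepsilon_jR/\rho$ of an affine function. Let $j\to\infty$. ∎

## 5. Liouville theorems

**Proof of Theorem C(2).** Part 1, applied to $u_+$ and $u_-$ with $R\to\infty$, shows that $J_u$ is bounded.

*Case 1: $J_u\equiv0$.* First let $v$ be any solution in $Q_2$ with $J_v\equiv0$ and $v(0,0)=0$. We claim that $v\equiv0$.

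Otherwise we may assume $v(x_1,t_1)>0$ with $t_1<0$. Let $(t_0,t_2)$ be the maximal open interval around $t_1$ on which $v(x_1,\cdot)>0$. Since $J_v\equiv0$, we have $v\ge0$ on $B_2\times(t_0,t_2]$. By (K1), $v(\cdot,t_2)>0$. Hence $t_2=0$ and $v(0,0)>0$, a contradiction.

By this claim and compactness, there is $C$ such that every bounded solution in $Q_2$ with $J_v\equiv0$ satisfies
$$\sup_{Q_1}|v|\le C|v(0,0)|+\tfrac14\sup_{Q_2}|v|.$$
Rescale and iterate this inequality for $u$. Since $u$ grows at most linearly, it is bounded. By (K1) it is constant.

*Case 2: $\sup J_u>0$.* Multiply $u$ by a constant so that $\sup J_u=1$. By Lemma 1 and (K1), some sequence $u_j=u_{R_j}$ with $R_j\to\infty$ converges locally uniformly to an ancient solution $U$. It satisfies $U(0,0)=0$ and $J_U\le1$. If $U=e\cdot x$ with $|e|=1$, Proposition 6(b) finishes the proof.

Otherwise Lemma 3 gives $\tau\in(0,1)$ such that $J_U<1$ for $-\tau\le t\le0$. For $\eta\in(0,1]$ take
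$$\kappa=\eta,\qquad\psi=\eta\,(|x|^2-t/\tau).$$
Then $\mu\le C\eta/\tau$ for $|x|\le1$. So we can fix $r_0\le1/64$, *independently of $\eta$*, such that (7) holds whenever $0<r,\varepsilon\le r_0$. Let
$$\mathcal D=\{|x|\le1,\ |x-y|\le r_0,\ -\tau\le t\le0\}.$$
Now choose $\eta$ so small that $J_U\le e^{-2\eta}$ on the compact face $|x-y|=r_0$. For large $j$, $J_{u_j}\le e^{-\eta}$ on that face.

Consider the continuous function
$$\Phi=\frac{4e^{-\psi}\,(u_j)_+(x,t)\,(u_j)_-(y,t)}{\omega(|x-y|)^2}\quad\text{on }\mathcal D.$$
It vanishes where $x=y$. Elsewhere (6) gives $\Phi\le e^{\eta/2-\psi}J_{u_j}$. Hence $\Phi\le e^{-\eta/2}$ on each of the faces $|x|=1$, $t=-\tau$ and $|x-y|=r_0$. By Lemma 2(a) the same bound holds throughout $\mathcal D$. Letting $\varepsilon\to0$, we get $J_{u_j}\le e^{\psi-\eta/2}$ in $\mathcal D$.

For any fixed $x\ne y$ and $t\le0$, it follows that
$$J_u(x,y,t)=J_{u_j}\big(x/R_j,\ y/R_j,\ t/R_j^p\big)\le e^{-\eta/2+o(1)}.$$
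This contradicts $\sup J_u=1$. ∎

For Theorem B(2) we need a variant. Say that $u$ has **planar sign** if $u\ell\ge0$ for some affine $\ell\not\equiv0$. This includes functions of one sign. The property is preserved by rescaling and by affine changes of $x$. It is also preserved by a.e. limits, as one sees by normalizing the coefficients of $\ell$.

**Proposition 7.** *Assume (2). Let $u$ be an ancient solution of (1) with planar sign, $u(0,0)=0$ and $\sup_{P_R}|u|=O(R)$ as $R\to\infty$. Then $u$ is affine.*

*Proof.* If $\ell$ is constant, we may assume $u\ge0$. Suppose $u(x_1,0)>0$. Then $u$ has a positive lower bound near $(x_1,0)$, and the first estimate in (K2), with $M$ small, gives $u(0,0)>0$. Hence $u(\cdot,0)\equiv0$. The second estimate in (K2), with $R\to\infty$, gives $u\equiv0$.

Otherwise, after a rigid motion, $\ell=x_n$, and $u$ vanishes on $\{x_n=0\}$. Let
$$a_\pm=\sup_{\{\pm x_n>0\}}\frac{u}{x_n}.$$
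For $R\ge1$ the functions $u_R$ are uniformly bounded on $\overline{P_1}$. Maximize $\zeta^4u_R/\omega(x_n)$ on $\overline{P_1}\cap\{x_n\ge0\}$, with $\zeta$ and $\kappa$ as in the proof of Theorem C(1). A large maximum implies (7), as it did there, contrary to Lemma 2(b). So $u_R\le Cx_n$ on $P_{1/2}\cap\{x_n>0\}$, and $a_+<\infty$. Likewise $a_-<\infty$.

By Lemma 1 and (K2), some sequence $u_j=u_{R_j}$ with $R_j\to\infty$ converges locally uniformly to a solution $U$. We claim $U=a_+x_n$ in $\{x_n>0\}$. This is clear if $a_+=0$, so let $a_+>0$.

We have $0\le U\le a_+x_n$ in that half-space. Near any point of it where $U=a_+x_n$, both functions are smooth positive solutions with nonzero gradient. The classical strong maximum principle then gives equality throughout the half-space, at that time and all earlier times. So if the claim fails, there is $\tau \in (0,1)$ with $U<a_+x_n$ for $x_n>0$ and $-\tau\le t\le0$.

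Choose $\psi,\kappa,r_0$ as in Case 2 above. Then choose $\eta$ so that $U\le e^{-2\eta}a_+x_n$ on the face $x_n=r_0$ of
$$\{|x|\le1,\ 0\le x_n\le r_0,\ -\tau\le t\le0\}.$$
For large $j$, the function $e^{-\psi}u_j/(a_+\omega(x_n))$ is at most $e^{-\eta/2}$ on the parabolic boundary of this set. By Lemma 2(b) the same bound holds inside. Letting $\varepsilon\to0$ and scaling back gives $a_+\le e^{-\eta/2}a_+$, a contradiction.

Similarly $U=a_-x_n$ in $\{x_n<0\}$. Since $U$ solves (1), $a_+=a_-$. If this number is zero, then $u\equiv0$. Otherwise rescale it to $1$ and apply Proposition 6(b). ∎

## 6. Proof of Theorems A and B

We treat two settings together, with a small parameter $\beta\in(0,1)$:

- **Setting I:** $|q+1-p|\le\beta$, and $u$ has arbitrary sign.
- **Setting II:** $q$ is fixed in the range (2), and $u$ has planar sign.

Put $\theta=q+1+\beta(q+1-p)\in[1,\Theta]$ and $T_r=B_r\times(-r^\theta,0]$. The scaling $u\mapsto r^{-1-\beta}u(rx,r^\theta t)$ preserves (3).

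**Proposition 8 (decay or regularity).** *In either setting there is $\beta>0$ with the following property. Let $u$ solve (3) in $T_{1/\beta}$, with $G(0,0)=I$, $[G]\le\beta$ and*
$$\|u\|_{L^\infty(T_r)}\le(2r)^{1+\beta}\qquad\text{for }1\le r\le1/\beta.$$
*Then either $\|u\|_{L^\infty(T_{1/2})}\le2^{-1-\beta}$, or $u$ is $(\alpha_1,1/\beta)$-regular.*

*Proof.* Take counterexamples $u_j$ with $\beta_j\to0$. By Lemma 1 and (K1) or (K2), a subsequence converges in $L^\infty_{\rm loc}$ to a continuous ancient solution $U$ of (1). In Setting I the limit exponent is $p-1$. We have $|U|\le2r$ on $P_r$ for $r\ge1$. Also $U\not\equiv0$, because the first alternative fails.

If $U(0,0)\ne0$, then (K3) applies to $u_j$ for large $j$, after a rescaling with $M=U(0,0)$ and a fixed small $R$.

If $U(0,0)=0$, then Theorem C(2) or Proposition 7 gives $U=\xi\cdot x$ with $\xi\neq0$. Proposition 6(a) then applies to $u_j$ for large $j$, after a rescaling with $M=|\xi|$ and $R=1$.

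In both cases $u_j$ is $(\alpha_1,K)$-regular with $K$ independent of $j$. This is a contradiction once $1/\beta_j\ge K$. ∎

**Proof of Theorem A.** The argument works in both settings. Fix a point of $Q_{3/4}$. By a translation, a linear change of $x$ and a rescaling, we may assume that it is the origin and that
$$|u|\le1\ \text{ in }T_{1/\beta},\qquad G(0,0)=I,\qquad[G]\le\beta.$$
Let $u^{(k)}(x,t)=2^{k(1+\beta)}u(2^{-k}x,2^{-k\theta}t)$. If the first alternative of Proposition 8 holds for $u^{(0)},\dots,u^{(k-1)}$, then
$$\|u\|_{L^\infty(T_r)}\le(2r)^{1+\beta}\qquad\text{for }2^{-k}\le r\le1/\beta.\tag{19}$$
So $u^{(k)}$ again satisfies the hypotheses.

Put $\alpha_2=\min\{\alpha_1,\beta\}$. If the first alternative always holds, (19) shows that $u$ is $(\alpha_2,K)$-regular with $l=0$. Otherwise let $k$ be the first index where it fails, and let $R=2^{-k}$. For $r\ge\beta R$, use (19) and $l=0$. For $r<\beta R$, the second alternative gives an affine $l$ of bounded slope with
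$$|u-l|\le\beta^{-1}R^{1+\beta}(r/R)^{1+\alpha_1}\le\beta^{-1}r^{1+\alpha_2}\quad\text{in }B_r\times(-r^\Theta,0].$$

Thus the original solution is $(\alpha_2,K)$-regular at every point of $Q_{3/4}$, with a uniform $K$. In particular it has a representative that is Lipschitz in $x$ and $1/\Theta$-Hölder continuous in $t$. Campanato's characterization, applied on time slices, bounds $Du(\cdot,t)$ in $C^{\alpha_2}$. Comparing with difference quotients of small step $h$ gives
$$|Du(x,t)-Du(x,s)|\le C\big(h^{\alpha_2}+h^{-1}|t-s|^{1/\Theta}\big).$$
Optimizing in $h$ proves Hölder continuity in time. The estimates for Trudinger's equation follow by scaling and homogeneity. ∎

**Proof of Theorem B.** Interior regularity has just been proved in both cases. Near a boundary point use normal coordinates $(y',s)$, where $s$ is the distance to $\partial\Omega$. Write the volume element as $j(y',s)\,dy'ds$ and set $y_n=\int_0^sj(y',s')\,ds'$.

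The change of variables $x\mapsto y$ is smooth and preserves volume. It therefore transforms (1) into (3) in $\{y_n>0\}$, with $G_{ik}=Dy_i\cdot Dy_k$. On $\{y_n=0\}$ we have $G_{in}=0$ for $i<n$.

Let $\mathcal R$ be the reflection in $\{y_n=0\}$. Extend $G$ and $u$ by
$$G(\mathcal Ry)=\mathcal RG(y)\mathcal R,\qquad u(\mathcal Ry,t)=-u(y,t).$$
The extended $G$ is Lipschitz, and the extended $u$ lies in $L^p(W^{1,p})$ because its trace vanishes. It solves (3) across the hyperplane. Indeed, the even part of a test function contributes zero by symmetry, and the odd part vanishes on the hyperplane and is admissible on each side.

In case 1 we are in Setting I, with $\gamma=\frac12$. In case 2 we have $uy_n\ge0$, so we are in Setting II. The preceding proof applies in both cases. ∎

## 7. Proof of Theorem D

Let $k=q-1\ge32$ and $0<a\le1$. For $t<0$ set
$$u(x,t)=\tau^aU(|x|/\tau),\qquad\tau^{2+ak}=-(2+ak)\,t/q.$$
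Then $u$ solves (1) with $n=p=2$ if
$$U''+\frac{U'}r=|U|^k(rU'-aU),\qquad U(0)=-1,\quad U'(0)=0.$$
This problem has a unique local solution, which depends continuously on $a$ and continues as long as $U$ stays bounded. Let a dot denote $d/ds$, where $s=\log r$. With $P=rU'$ and $V=r^2|U|^k$,
$$\dot U=P,\qquad\dot P=V(P-aU).$$

We work on the maximal initial interval where $P>aU$. There $P$ is positive and increasing, so $U$ crosses zero at some $s_0$ in this interval. For $s>s_0$, the ratio $N=P/U$ satisfies
$$\dot N=V(N-a)-N^2,\qquad\dot V=(2+kN)V.\tag{20}$$

Let $\mathcal A$ be the set of $a\in(0,1]$ for which the interval ends with $N=a$ at a finite $s$. It is open, because $\dot N=-a^2$ there. Let $\mathcal B$ be the set of $a$ for which $N>2$ and $V>4$ at some $s>s_0$ in the interval. It is also open. By (20) the region $\{N>2,\ V>4\}$ is forward invariant, so $\mathcal A\cap\mathcal B=\emptyset$.

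*Small $a$ belong to $\mathcal B$.* As $a\to0$, $U\to-1$ locally uniformly. So the radius $r_*$ where $U=-\frac12$ tends to infinity. While $-\frac12<U<0$ we have $dP/dU\ge r_*^2|U|^k$, hence $P(s_0)\to\infty$. For small $a$, $U$ therefore reaches $1$ with $N=P>2$ and $V\ge r_*^2>4$.

*The value $a=32/k$ belongs to $\mathcal A$.* For $s<s_0$, the ratio $M=P/|U|$ increases from $0$ to $\infty$, and
$$\dot M=M^2+V(M+a),\qquad\dot V=(2-kM)V.$$
Thus $dV/dM\le(2-kM)_+/a$, which gives $V\le2/(ka)=1/16$.

Let $s_1$ be the point where $M=4/k$, and put $m=|U(s_1)|$. On $(s_1,s_0)$ we have $\dot V\le-2V$ and $\dot P/P=V(1+a/M)\le9V$. Hence
$$P(s_0)\le e^{9/32}\,\frac{4m}k<\frac{6m}k.$$
Suppose $a\notin\mathcal A$. Then $U$ reaches $m/4$ at some $s_2$ while $P>aU$. Since $P\ge4m/k$ after $s_1$, we have $s_2-s_1\le5k/16$. So on $(s_0,s_2)$,
$$\frac{dP}{dU}\le V\le V(s_1)\,e^{5k/8}\,4^{-k}\le2^{-k}.$$
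Therefore $P(s_2)<6m/k+2^{-k}m/4<8m/k=aU(s_2)$, a contradiction.

*Conclusion.* By connectedness, some $a\in(0,32/k)$ lies in neither set. For this $a$ we have $N>a$ as long as the solution exists, and $N\le2$ wherever $V>4$. Hence $U$ does not blow up, and $V\ge ce^{2s}$ for large $s$. Integrating (20) gives $\int_s^{s+1}V(N-a)\le6$ for large $s$. So $N-a$ is integrable at infinity, and
$$r^{-a}U(r)\to c>0,\qquad|U'(r)|\le Cr^{a-1}.$$

Consequently $u$ extends continuously to $t=0$, with $u(x,0)=c|x|^a$. Since $|Du|\le C|x|^{a-1}\in L^2_{\rm loc}(\mathbb R^2)$, it is a weak solution up to $t=0$. As $a<1$, the function $u(\cdot,0)$ is not Lipschitz, so $Du$ is unbounded near the origin. ∎
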